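\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theoremx}{Theorem}
\renewcommand{\theTheoremx}{\Alph{Theoremx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
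\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{$F$-pure rings have Noetherian canonical algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the canonical algebra of a normal $F$-pure domain, essentially of finite type over an $F$-finite field, is Noetherian. Such a ring therefore becomes $\Q$-Gorenstein after a small modification. The version for pairs gives the existence of $F$-split flips in every dimension and every prime characteristic. We also show that a divisorial algebra over such a local ring is Noetherian as soon as it is Noetherian at the splitting prime, and we apply this to the deformation of $F$-purity.
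\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a normal domain, essentially of finite type over an $F$-finite field $k$ of characteristic $p>0$. The ring $R$ is \emph{$F$-pure} if the inclusion $R\subseteq R^{1/p}$ splits. These rings play the role that log canonical singularities play in characteristic zero \cite{HW02}. Unlike log canonicity, however, $F$-purity is defined without asking that the canonical divisor $K_R$ be $\Q$-Cartier, and much of the theory is available only when it is. Deformation is a typical case. The examples of Fedder \cite{Fed83} and Singh \cite{Sin99} show that $F$-purity need not pass from $R/(f)$ to $R$. Polstra and Simpson \cite{PS23} proved that it does when $R$ is local and $\Q$-Gorenstein and $R/(f)$ is $(G_1)$ and $(S_2)$, and with Tucker they strengthened this to inversion of adjunction \cite{PST}.

One would like to know how far an $F$-pure ring can be from a $\Q$-Gorenstein one. For a torsion divisor the tool of choice is the cyclic cover. For an arbitrary divisor $D$ its place is taken by the divisorial algebra
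\[
\cR(D)=\bigoplus_{m\geq 0}R(\lfloor mD\rfloor)t^m,
\]
which is the symbolic Rees algebra $\bigoplus I^{(m)}t^m$ when $D$ is integral and $R(D)=I$ is an ideal. This algebra is Noetherian exactly when $D$ becomes $\Q$-Cartier and relatively ample on a small projective modification of $\Spec(R)$ \cite[Lemma~6.2]{KM98}. Finite generation fails for general $D$, already on the cone over an ordinary elliptic curve \cite{Ree58}. Our main result is that it never fails for the canonical divisor.

\begin{Theoremx}[Corollary~\ref{cor:canonical}]\label{thmA}
Let $R$ be a normal $F$-pure domain, essentially of finite type over $k$. Then $\cR(K_R)$ is Noetherian. Consequently there is a small projective birational morphism $Y\to\Spec(R)$ with $Y$ normal, $\Q$-Gorenstein, and $F$-pure. More generally, $\cR(K_R+\Delta)$ is Noetherian for every sharply $F$-pure pair $(R,\Delta)$.
\end{Theoremx}

The statement for pairs says that the flip of a flipping contraction exists whenever the base of the contraction is sharply $F$-pure. This hypothesis means that the source is Frobenius split over the base, which is stronger than local $F$-purity of the source. There is no restriction on the dimension or on $p$. To our knowledge, the earlier results of this kind come from the minimal model program in low dimension. Flips of threefolds were constructed for $p>5$ in \cite{HX15,Bir16} and, for log canonical pairs, in \cite{Wal18}. Certain flips of fourfolds were constructed in \cite{HW23}.

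In characteristic zero, flips were obtained for log terminal pairs in \cite{BCHM}. The log canonical case needed substantial further work by Birkar \cite{Bir12} and by Hacon and Xu \cite{HX13}, and Theorem~\ref{thmA} is a prime characteristic counterpart of their theorem. Hacon and Xu also proved that a good minimal model over an open set of the base extends, provided every log canonical center meets the preimage of that open set. We prove a counterpart of this as well. Recall from \cite{AE05} that the \emph{splitting prime} $\cP$ of an $F$-pure local ring consists of the elements $c$ such that no $R$-linear map $R^{1/p^e}\to R$ sends $c^{1/p^e}$ to $1$. It defines the smallest center of $F$-purity.

\begin{Theoremx}[Theorem~\ref{thm:splittingprime}]\label{thmB}
Let $(R,\fm)$ be a normal $F$-pure local domain, essentially of finite type over $k$, with splitting prime $\cP$. Let $D$ be a $\Q$-divisor. Then $\cR(D)$ is Noetherian if and only if $\cR(D)\otimes_RR_\cP$ is Noetherian. In particular, $\cR(D)$ is Noetherian if $D$ is $\Q$-Cartier at $\cP$.
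\end{Theoremx}

The case $\cP=0$, that of strongly $F$-regular rings, was conjectured in \cite{AHP}; see \cite{CEMS18,DST} for its consequences and for a version for monoid algebras. The subject of this article is the case $\cP\neq 0$. There the $F$-signature vanishes \cite{AL03}, so the free summands of $R^{1/p^e}$ have density zero, and the conclusion really depends on $D$.

We next return to deformation. In the families considered by Polstra and Simpson, finite generation passes from the generic fiber to the total space. Moreover, if only the generic fiber is $\Q$-Gorenstein, then $F$-purity of the pair $(R,\Div(f))$ can be read off from the special fiber of a quasi-Gorenstein family.

\begin{Theoremx}[Theorem~\ref{thm:deformation}]\label{thmC}
Let $(R,\fm)$ be a normal local domain, essentially of finite type over $k$, and let $0\neq f\in\fm$.
\begin{enumerate}
\item Suppose that $R$ is $\Q$-Gorenstein and $R/(f)$ is $(G_1)$, $(S_2)$, and $F$-pure. If a Weil divisor $D$ is $\Q$-Cartier on $\Spec(R_f)$, then $\cR(D)$ is Noetherian and $\cR(D)/(f)$ is $F$-pure.
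\item Suppose that $R_f$ is $\Q$-Gorenstein. Then $(R,\Div(f))$ is $F$-pure if and only if $\cR(-K_R)$ is Noetherian and $\cR(-K_R)/(f)$ is $F$-pure.
\end{enumerate}
\end{Theoremx}

All three results follow from one statement about graded rings.

\begin{Theoremx}[Theorem~\ref{thm:main}]\label{thmD}
Let $S=\bigoplus_{m\geq0}S_m$ be a graded Krull domain such that $R=S_0$ is essentially of finite type over $k$. Assume that $S$ is a graded subring of a Noetherian $\mathbb N$-graded domain with degree zero part $R$. Let $c\in R$. If $S_c$ is Noetherian and some $S$-linear map $S^{1/p^e}\to S$ with $e\geq1$ sends $c^{1/p^e}$ to $1$, then $S$ is Noetherian.
\end{Theoremx}

\subsection{Notation, conventions, and organization of the paper}

Throughout, $k$ is an $F$-finite field of characteristic $p>0$. Rings essentially of finite type over $k$ are $F$-finite and excellent. We work with these rings, and not with all $F$-finite rings, because Section~\ref{sec:continuity} uses de Jong's alterations. The letters $q,q',Q$ denote powers of $p$. For a domain $S$ we write $S_\perf=\bigcup_qS^{1/q}$. If $S$ is graded, then $S^{1/q}$ is graded by $\frac1q\Z$, and $S_+$ is the ideal generated by the homogeneous elements of positive degree. Condition $(G_1)$ means Gorenstein in codimension one.

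Section~\ref{sec:prelim} collects standard material. Section~\ref{sec:continuity} proves a continuity theorem which uses normality but no splitting. Section~\ref{sec:main} proves Theorem~\ref{thmD} and deduces the other theorems from it.

\section{Preliminary Results}\label{sec:prelim}

\subsection{Section rings and splittings along divisors}\label{subsec:sections}

Let $X$ be a normal integral scheme with function field $K$. Assume that $X$ is projective over $R=H^0(X,\cO_X)$ and that $R$ is essentially of finite type over $k$. The case $X=\Spec(R)$ is allowed. For a $\Q$-divisor $D=\sum d_PP$ put
\[
\cR(X,D)=\bigoplus_{m\geq0}H^0(X,\lfloor mD\rfloor)t^m\subseteq K[t].
\]
This is the set of elements of $K[t]$ on which all of the discrete valuations
\begin{equation}\label{eq:gauss}
\ord_{P,D}\Big(\sum f_mt^m\Big)=\min_m\{\ord_P(f_m)+md_P\}
\end{equation}
are nonnegative, so it is a Krull domain. Up to linear equivalence, $D\leq H$ for an ample Cartier divisor $H$. Hence $\cR(X,D)$ is a graded subring of the Noetherian domain $\cR(X,H)$. For $n\geq1$ the ring $\cR(X,D)$ is Noetherian if and only if $\cR(X,nD)$ is. Indeed, the second is a direct summand of the first, and the first is integral over the second with a finite extension of fraction fields.

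Let $E$ be an effective Weil divisor. A \emph{splitting along $E$} is a $K$-linear map $\varphi:K^{1/q}\to K$, for some $q>1$, such that $\varphi(1)=1$ and $\varphi(\cO_X(E)^{1/q})\subseteq\cO_X$. For an effective $\Q$-divisor $\Delta$, the pair $(X,\Delta)$ is \emph{globally sharply $F$-split} if for some $q$ there is a splitting $K^{1/q}\to K$ along $\lceil(q-1)\Delta\rceil$. For affine $X$ we say \emph{sharply $F$-pure}. We do not assume that $K_X+\Delta$ is $\Q$-Cartier.

\begin{lemma}\label{lem:splittings}
Let $\varphi:K^{1/q}\to K$ be a splitting along $E$.
\begin{enumerate}
\item If $N$ is a Weil divisor, then $\varphi(\cO_X(qN+E)^{1/q})\subseteq\cO_X(N)$.
\item There is a splitting along every effective Weil divisor supported on the support of $E$.
\item The map $\varphi$ is a splitting along a divisor $G\geq E$ with $G\sim(1-q)K_X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) can be checked in codimension one, where $N$ is principal. By (1), $\varphi\circ\varphi^{1/q}$ is a splitting along $(q+1)E$, and iterating gives (2). Statement (3) is duality for the Frobenius morphism; see \cite[Section~4]{SS10}.
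\end{proof}

We extend a $K$-linear map $\varphi:K^{1/q}\to K$ to a graded $K[t]$-linear map $K[t]^{1/q}\to K[t]$ by sending $f^{1/q}t^{m/q}$ to $\varphi(f^{1/q})t^{m/q}$ if $q\mid m$, and to $0$ otherwise. If $\varphi(\cO_X^{1/q})\subseteq\cO_X$ and $D$ is integral, then this extension maps $\cR(X,D)^{1/q}$ into $\cR(X,D)$, as one again checks in codimension one.

\subsection{Integral closure and valuation rings}

The first lemma is the Frobenius closure form of the Brian\c{c}on--Skoda theorem; compare \cite[Chapter~13]{HS06}.

\begin{lemma}\label{lem:BS}
Let $A$ be a Noetherian domain of characteristic $p$ and dimension at most $d$, and let $I\subseteq A$ be an ideal. Then $\overline{I^{d+1}}\subseteq IA_\perf$.
\end{lemma}

\begin{proof}
Let $y\in\overline{I^{d+1}}$. We must show that $y^q\in I^{[q]}$ for $q\gg0$. This can be checked locally and after a faithfully flat extension. So we may assume that $A$ is local with infinite residue field and that $I$ is proper and nonzero. Then $I$ has a reduction $J$ with at most $d$ generators. There is an $n_0$ with $y^n\in J^{(d+1)(n-n_0)}$ for all $n\geq n_0$. Hence $y^q\in J^{dq}\subseteq J^{[q]}$ for $q\gg0$.
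\end{proof}

The second lemma is an observation of Datta and Smith \cite{DS16}.

\begin{lemma}\label{lem:DVR}
Let $V$ be a discrete valuation ring with $F$-finite fraction field $L$. If there is a nonzero $V$-linear map $\varphi:V^{1/q}\to V$ with $q>1$, then $V$ is $F$-finite.
\end{lemma}

\begin{proof}
The pairing $(x,y)\mapsto\varphi(xy)$ on $L^{1/q}$ is nondegenerate. If $u_1,\dots,u_N\in V^{1/q}$ form an $L$-basis of $L^{1/q}$, then $x\mapsto(\varphi(xu_i))_i$ embeds $V^{1/q}$ in $V^N$.
\end{proof}

We also need a special case of Moret-Bailly's extension of Greenberg's approximation theorem.

\begin{theorem}[\cite{MB12}]\label{thm:greenberg}
Let $(\Omega,v)$ be a complete algebraically closed field with a nontrivial real valuation and valuation ring $V$. Let $P_1,\dots,P_h\in V[z_1,\dots,z_n]$. There are constants $N$ and $\delta$ with the following property. If $\rho\geq0$ and $a\in V^n$ satisfies $v(P_i(a))\geq N\rho+\delta$ for all $i$, then the $P_i$ have a common zero $a'\in V^n$ with $v(a_j-a'_j)\geq\rho$ for all $j$.
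\end{theorem}

\subsection{Semivaluations}

Let $B$ be a domain of characteristic $p$ with a fixed element $c\neq0$. We write $\cM(B)$ for the set of maps $\nu:B\to[0,\infty]$ such that
\[
\nu(ab)=\nu(a)+\nu(b),\qquad \nu(a+b)\geq\min\{\nu(a),\nu(b)\},
\]
and $\nu(0)=\infty$, $\nu(1)=0$, $\nu(c)=1$. With the topology of pointwise convergence, $\cM(B)$ is compact and Hausdorff. Every $\nu\in\cM(B)$ extends uniquely to $B_c$ and to its perfection, and $\nu\mapsto\nu(x)\in(-\infty,\infty]$ is continuous for each $x$. For a set $I$ of elements we write $\nu(I)=\inf_{x\in I}\nu(x)$.

Suppose that $B$ is graded and $\deg(c)=0$. For $\lambda\in\mathbb R$ the formula
\[
\nu^\lambda\Big(\sum x_m\Big)=\min_m\{\nu(x_m)+\lambda m\},
\]
where $x_m$ is homogeneous of degree $m$, defines a semivaluation on $B_c$. It belongs to $\cM(B)$ if $\lambda\geq0$. We call $\nu$ \emph{graded} if $\nu=\nu^0$.

\section{Continuity of asymptotic orders}\label{sec:continuity}

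The next theorem will let us pass from statements about one semivaluation to uniform statements. It is an algebraic form of the continuity of envelopes in non-Archimedean geometry. For smooth varieties that problem was treated with multiplier ideals in \cite{BFJ16}, and with test ideals and resolution of singularities in \cite{GJKM19}. Step 1 below follows the same idea. Steps 2 and 3 handle the singular points, which we cannot avoid since they contain the centers of $F$-purity.

\begin{theorem}\label{thm:continuity}
Let $B$ be a normal domain essentially of finite type over $k$, and let $0\neq c\in B$. Let $\Gamma\subseteq\cM(B)$ be a nonempty finite set of discrete valuations of $\Frac(B)$ with $F$-finite valuation rings. Put
\[
S=\{x\in B_c\mid\gamma(x)\geq0\text{ for all }\gamma\in\Gamma\},\qquad
\cK=\{\nu\in\cM(B)\mid\nu(S)\geq0\}.
\]
For every $\eta>0$ there is an open neighborhood $U$ of $\cK$ in $\cM(B)$ such that $\nu(x)\geq-\eta m$ whenever $\nu\in U$, $x\in S$, $m\geq 0$, and $c^mx\in B$.
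\end{theorem}

\begin{proof}
By \cite[Theorem~4.1]{dJ96} there is a projective, generically finite, surjective morphism $Y\to\Spec(B_c)$ with $Y$ regular and integral. Replace $B$ by its normalization in the function field of $Y$, and replace $\Gamma$ by the set of all extensions of its members. The new valuation rings are $F$-finite, because $F$-finite Noetherian rings are excellent \cite{Kun76}. The new ring $S$ is integral over the old one, so the new $\cK$ is the preimage of the old one under a closed surjection. It therefore suffices to treat the new data. Now $Y\to\Spec(B_c)$ is birational. Its fibers are geometrically connected since $B_c$ is normal.

\smallskip
\noindent\emph{Step 1: An upper semicontinuous function.}
Choose a relatively very ample line bundle $\cL$ on $Y$ such that $\mathcal Hom(F_*\cL,\cL)$ is globally generated. This is possible because
\[
\mathcal Hom(F_*(\mathcal H^{pn}),\mathcal H^{pn})\cong\mathcal Hom(F_*\cO_Y,\cO_Y)\otimes\mathcal H^{(p-1)n}
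\]
for any line bundle $\mathcal H$. Let $\xi_1,\dots,\xi_l$ be nonzero generators of the $B_c$-module $H=H^0(Y,\cL)$. Let $\alpha_1,\dots,\alpha_r$ be global sections generating $\mathcal Hom(F_*\cL,\cL)$. We view them as additive maps $H\to H$ with $\alpha_i(b^ps)=b\alpha_i(s)$.

Let $\cY$ be the space of points of $Y$, equipped with a real valuation of the residue field, which induce an element of $\cM(B)$. It is the union of the compact spaces $\cM(B[\xi_1/\xi_j,\dots,\xi_l/\xi_j])$, glued along closed subsets. The map $\pi:\cY\to\cM(B)$ is a closed continuous surjection, and we regard $\Gamma$ as a subset of $\cY$. For $s\in H$ and $y$ in the $j$th piece put $y(s)=y(s/\xi_j)$. This is a well-defined continuous function of $y$, and $\min_jy(\xi_j)=0$.

Let $B'\subseteq B_c$ be a finitely generated $B$-algebra. There is an integer $C(B')\geq 0$ such that for all $s\in H$ and $n\in\Z$,
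\begin{equation}\label{eq:coefficients}
y(s)\geq-n\text{ for all }y\in\pi^{-1}\cM(B')\ \Longrightarrow\ c^{\,n+C(B')}s\in\sum_jB'\xi_j.
\end{equation}
Indeed, the hypothesis makes $c^ns$ a global section of $\cO(1)$ on the normalization of the closure of $Y$ in $\mathbb P^{l-1}_{B'}$. These sections form a finitely generated $B'$-submodule of $H$.

There is a constant $C\geq0$ such that, for all $s\in H$, $y\in\cY$, $\gamma\in\Gamma$, and all $i$,
\begin{align}
\inf_{y'\in\cY}y'(\alpha_is)&\geq\tfrac1p\inf_{y'\in\cY}y'(s)-C,\label{eq:a1}\\
\gamma(\alpha_is)&\geq\tfrac1p\gamma(s)-C,\label{eq:a2}\\
\min_iy(\alpha_is)&\leq\tfrac1py(s)+C.\label{eq:a3}
\end{align}
Inequality \eqref{eq:a1} follows from \eqref{eq:coefficients} for $B'=B$, since $\alpha_i(\sum B\xi_j)$ is a finitely generated $B$-module. Inequality \eqref{eq:a2} follows in the same way from the $F$-finiteness of the valuation ring of $\gamma$. For \eqref{eq:a3}, note that $F_*\cL$ is locally free because $Y$ is regular. So $(\alpha_i):F_*\cL\to\cL^r$ is a split injection on each affine open set $\{\xi_j\neq0\}$. There are thus regular functions $u_{ij}$ on this set, independent of $s$, with $s/\xi_j=\sum_i(\alpha_i(s)/\xi_j)^pu_{ij}$. This gives \eqref{eq:a3}.

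For each power $q$ of $p$ define
\[
H_q=\{s\in H\mid\gamma(s)\geq-2C\text{ for all }\gamma\in\Gamma,\ \ y(s)\geq-q-2C\text{ for all }y\in\cY\}.
\]
This is a $B$-module containing the $\xi_j$, and it is finitely generated by \eqref{eq:coefficients}. Hence $\psi_q(y)=-y(H_q)/q$ is a continuous nonnegative function on $\cY$. By \eqref{eq:a1} and \eqref{eq:a2} we have $\alpha_i(H_{pq})\subseteq H_q$. Then \eqref{eq:a3} gives $\psi_{pq}\leq\psi_q+C/q$. So the functions $\psi_q+2C/q$ decrease to an upper semicontinuous function $\psi\geq 0$. Monotonicity has the following consequence.
\begin{itemize}
\item[$(*)$] If $\psi<a$ on a compact subset of $\cY$, then that subset has an open neighborhood on which $\psi_q<a$ for all $q\gg0$.
\end{itemize}

Let $\mu$ be the maximum of $\psi$ on $\pi^{-1}(\cK)$. It is enough to prove that $\mu=0$. Indeed, $(*)$ then gives an open set $U\supseteq\cK$ with $\psi_q<\eta$ on $\pi^{-1}(U)$ for all $q\gg0$. If $x\in S$ and $c^mx\in B$ with $m\geq1$, then $x^{\lfloor q/m\rfloor}\xi_j\in H_q$ for all $j$. Hence $\lfloor q/m\rfloor\nu(x)\geq-q\eta$ for $\nu\in U$, and we let $q\to\infty$.

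\smallskip
\noindent\emph{Step 2: The function $\psi$ is constant on a fiber.}
Suppose that the maximum $\mu$ is attained over $\nu_0\in\cK$. Let $B_c\to\Omega$ be a map to a complete algebraically closed valued field which induces $\nu_0$, and let $V$ be the valuation ring of $\Omega$. Then $S$ maps into $V$. The scheme $Z=Y\times_{B_c}\Omega$ is projective and connected. Its Berkovich analytification $Z^{\mathrm{an}}$ maps continuously onto $\pi^{-1}(\nu_0)$, and we pull back $\psi_q$ and $\psi$ along this map.

Let $Z_1$ be an irreducible component of $Z$, with its reduced structure. Let $z\in Z_1^{\mathrm{an}}$ and $a>\psi(z)$. By $(*)$ there is an open neighborhood $W$ of $z$ in $Z_1^{\mathrm{an}}$ on which $\psi_q<a$ for all $q\gg0$. The set $W$ is Zariski dense in $Z_1$ \cite[Section~3.4]{Ber90}. So the supremum over $W$ and the supremum over $Z_1^{\mathrm{an}}$ are both norms on the finite dimensional $\Omega$-vector space $H^0(Z_1,\cL)$, and they are equivalent. It follows that $\psi_q\leq a+O(1/q)$ on all of $Z_1^{\mathrm{an}}$. Therefore $\psi$ is constant on $Z_1^{\mathrm{an}}$. Since $Z$ is connected, $\psi=\mu$ on $Z^{\mathrm{an}}$. In particular,
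\begin{equation}\label{eq:fiber}
z(H_q)\leq-q\mu+2C\quad\text{for all }z\in Z(\Omega)\text{ and all }q.
\end{equation}

\smallskip
\noindent\emph{Step 3: Elimination.}
Let $(z_{ij})$ be an $l\times l$ matrix of variables. Consider the common zero locus in $Y\times\mathbb A^{l^2}$ of the $l$ sections $\sum_jz_{ij}\xi_j$. Its image in $\Spec B_c[z_{ij}]$ is closed. Choose defining equations $P_1,\dots,P_h\in B[z_{ij}]$ for this image. They have two properties.

First, a matrix $a'$ over $\Omega$ is a common zero of the $P_i$ if and only if the sections $\sum_ja'_{ij}\xi_j$ have a common zero in $Z(\Omega)$. Let $N$ and $\delta$ be the constants of Theorem~\ref{thm:greenberg} for the images of the $P_i$ in $V[z_{ij}]$.

Second, over $\Frac(B)$ each $P_i$ belongs to the prime ideal generated by the linear forms $\sum_jz_{ij}\xi_j/\xi_1$. So there is a constant $C'$ such that, for every matrix $a$ with entries in $S$,
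\begin{equation}\label{eq:resultant}
\min_i\gamma(P_i(a))\geq\min_i\gamma\Big(\sum_ja_{ij}\xi_j\Big)-C'\quad\text{for all }\gamma\in\Gamma.
\end{equation}

Now fix $\epsilon>0$. The set $\cK$ is the filtered intersection of the compact sets $\cM(B')$, where $B'\subseteq S$ runs over the finitely generated $B$-algebras. By $(*)$, one of these satisfies $\psi_q<\mu+\epsilon$ on $\pi^{-1}\cM(B')$ for all $q\gg0$. For such $q$ put $n_q=\lceil q(\mu+\epsilon)\rceil+C(B')$. Below, $O(1)$ denotes a quantity bounded independently of $q$.

Let $s_1,s_2,\dots$ be finitely many generators of $H_q$. By \eqref{eq:coefficients} we can write $c^{n_q}s_i=\sum_ja_{ij}\xi_j$ with $a_{ij}\in S$. The images of the rows $(a_{ij})_j$ span a submodule of $V^l$. As $V$ is a valuation ring, this submodule is spanned by $l$ of the rows, with repetitions allowed. Let $a$ be the square matrix formed by these rows. By \eqref{eq:fiber},
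\[
\min_iz\Big(\sum_ja_{ij}\xi_j\Big)\leq n_q-q\mu+2C\quad\text{for all }z\in Z(\Omega).
\]
Put $\rho=n_q-q\mu+2C+1=q\epsilon+O(1)$. By the first property, no common zero of the $P_i$ is congruent to $a$ modulo elements of valuation at least $\rho$. Theorem~\ref{thm:greenberg} gives an index $i$ with
\[
\nu_0(P_i(a))\leq Nq\epsilon+O(1).
\]
On the other hand, \eqref{eq:resultant} and the definition of $H_q$ give $\gamma(P_i(a))\geq n_q-2C-C'$ for all $\gamma\in\Gamma$. Hence $P_i(a)\in c^{\lfloor n_q-2C-C'\rfloor}S$. Since $\nu_0\in\cK$, we obtain
\[
\nu_0(P_i(a))\geq q\mu+O(1).
\]
Letting $q\to\infty$ gives $\mu\leq N\epsilon$. The constant $N$ does not depend on $\epsilon$, so $\mu=0$.
\end{proof}

\section{Finite generation over \texorpdfstring{$F$}{F}-pure rings}\label{sec:main}

\subsection{Finite generation specializes along split elements}

We begin with an outline of the proof of Theorem~\ref{thmD}. Each semivaluation has an asymptotic order on $S$, and if $S$ is Noetherian then some homogeneous element attains it. Conversely, the splitting along $c$ leaves room for a small error. It is enough that finitely many elements attain all asymptotic orders up to a small power of $c$, because a division theorem then finishes the proof. This use of division is modeled on Siu's analytic approach to finite generation \cite{Siu08}, and the room for error corresponds to Shokurov's saturation \cite{Sho03}. By Theorem~\ref{thm:continuity} and compactness, we may look for these elements one semivaluation at a time.

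On the centers of $F$-purity the elements exist by induction. Away from the centers we compute a determinant on $S^{1/q}$. Free summands of $S^{1/q}$ are too scarce for this, so we use maps to an ideal $T$ which serves as a test ideal. These maps have positive density. We then remove $T$ from the conclusion with the Cayley--Hamilton theorem, in the manner of Huneke's argument with strong test ideals \cite{Hun97}.

The induction takes place in the following setting, where $S$ need not be normal.

\begin{setting}\label{setting}
Let $S=\bigoplus_{m\geq0}S_m$ be a graded domain with $S_+\neq0$ such that $R=S_0$ is essentially of finite type over $k$. Let $0\neq c\in R$. We assume given:
\begin{enumerate}
\item a subring $B=R[b_1,\dots,b_l]$, with the $b_i\in S$ homogeneous of positive degree, and an integer $C$ such that $c^{Cm}S_m\subseteq B$ for all $m$;
\item a degree preserving $S$-linear map $\Phi:S^{1/q_0}\to S$ with $q_0>1$ and $\Phi(c^{1/q_0})=1$.
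\end{enumerate}
Then $B_c=S_c$, and each $S_m$ is a finitely generated $R$-module. Let $\cX$ be the compact set of graded $\nu\in\cM(B)$ with $\min_i\nu(b_i)=0$. For $\nu\in\cX$ put
\[
w(\nu)=\inf_{m\geq1}\frac{\nu(S_m)}m\in[-C,0],\qquad\tilde\nu=\nu^{-w(\nu)}.
\]
Thus $\tilde\nu(S)\geq0$ and $\inf_{m\geq1}\tilde\nu(S_m)/m=0$. Define $n$ by $[\Frac(S)^{1/p}:\Frac(S)]=p^n$, and put $\ell=\dim(R)+\operatorname{trdeg}_R(S)+1$.
\end{setting}

In this subsection $q,q',Q$ are powers of $q_0$. Let $\Phi_q:S^{1/q}\to S$ be the iterates of $\Phi$, so that $\Phi_{qq'}=\Phi_{q'}\circ\Phi_q^{1/q'}$. The map $\Phi_q$ sends $c^{1/q_0+1/q_0^2+\dots+1/q}$ to $1$. Hence, for $q>1$ and $\vartheta\in\frac1q\Z\cap[0,1/q_0]$,
\begin{equation}\label{eq:margin}
\text{some map }\Phi_q(c^a\,\cdot\,):S^{1/q}\to S\text{ with }a\geq0\text{ sends }c^\vartheta\text{ to }1.
\end{equation}
In particular all of the inclusions $S^{1/q}\subseteq S^{1/qq'}$ split. An ideal $I$ is \emph{compatible} if $\Phi(I^{1/q_0})\subseteq I$. A compatible ideal is radical, and a proper compatible ideal does not contain $c$.

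We first prove the division theorem.

\begin{lemma}\label{lem:division}
In Setting~\ref{setting}, let $\Sigma\subseteq S_\perf$ be a finite set of homogeneous elements containing $b_1,\dots,b_l$. Let $0<\theta\in\Z[1/p]$, and suppose that $\tilde\nu(\Sigma)<\theta$ for all $\nu\in\cX$. Then there is an $M$ such that $c^{\ell\theta}x\in\Sigma S_\perf$ for every homogeneous $x\in S_\perf$ of degree at least $M$.
\end{lemma}

\begin{proof}
Let $J$ be the largest degree of an element of $\Sigma$, and put $M=\ell J$. The Noetherian domain $A=B[\Sigma,x,c^\theta]$ has dimension at most $\ell-1$. By Lemma~\ref{lem:BS} and the valuative criterion for integral closure, it suffices to show that
\[
v(c^{\ell\theta}x)\geq\ell v(\Sigma)
\]
for every discrete valuation $v$ of $\Frac(A)$ which is nonnegative on $A$. Put $h=\min_iv(b_i)/\deg(b_i)$.

Suppose that $v(c)=0$. A power of $x$ lies in $B_c$, so $v(x)\geq hM$. Since $v(\Sigma)\leq hJ$, the inequality holds.

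Otherwise normalize $v$ so that $v(c)=1$. Then $\nu=v^{-h}$ belongs to $\cX$. On homogeneous elements we have $v=\tilde\nu+h'\deg$, where $h'=h+w(\nu)$. Put $h''=\max\{h',0\}$. Then $v(\Sigma)\leq\theta+Jh''$. We also have $v(x)\geq Mh''$, because $\tilde\nu(x)\geq0$ and $v(x)\geq0$. The inequality follows.
\end{proof}

The next lemma is our substitute for positivity of the $F$-signature.

\begin{lemma}\label{lem:T}
In Setting~\ref{setting} there is a nonzero homogeneous compatible ideal $T\subseteq S$ which is generated, as an abelian group, by elements $\tau$ with the following property. There is a $q'$, depending on $\tau$, such that for every $q$ there are elements $r_1,\dots,r_{q^n}\in S^{1/qq'}$ and $S$-linear maps $\varphi_1,\dots,\varphi_{q^n}:S^{1/qq'}\to T$ with
\[
\varphi_i(r_j)=\delta_{ij}\tau,\qquad\varphi_i(S_+^{1/qq'})\subseteq T_+:=T\cap S_+.
\]
\end{lemma}

\begin{proof}
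Choose homogeneous elements $u_j\in S^{1/q_0}$ which form a basis of $\Frac(S)^{1/q_0}$ over $\Frac(S)$. Take the dual basis for the pairing $\Phi(xy)$ and clear denominators. We obtain $u_i'\in S^{1/q_0}$ and $0\neq g\in S$ with $\Phi(u_i'u_j)=\delta_{ij}g$. After passing to homogeneous components of $g$ and the $u_i'$, we may assume that $g$ is homogeneous.

For every $q$ there are $q^n$ pairs $v_i,v_i'\in S^{1/q}$ with $\Phi_q(v_i'v_j)=\delta_{ij}g^2$. This is clear for $q=1$. Given such pairs for $q$, the products
\[
u_av_i^{1/q_0}\quad\text{and}\quad u_a'(v_i')^{1/q_0}g^{1-2/q_0}
\]
are such pairs for $q_0q$.

Put $T=\sum_{q'}\Phi_{q'}((g^3S)^{1/q'})$. This is a homogeneous compatible ideal. It contains $g$, by \eqref{eq:margin} with $\vartheta=0$ and the equality $g=(g^{q'})^{1/q'}$ for $q'\geq3$. For $\tau=\Phi_{q'}((g^3s)^{1/q'})$ with $s\in S$, take
\[
r_j=v_j^{1/q'},\qquad\varphi_i(x)=\Phi_{qq'}\big((gsv_i')^{1/q'}x\big).
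\]
Then $\varphi_i(r_j)=\delta_{ij}\tau$. The image of $\varphi_i$ lies in $\Phi_{q'}((gS)^{1/q'})\subseteq T$, and $\varphi_i$ does not lower degrees.
\end{proof}

Fix this ideal $T$. Given $\nu\in\cX$, choose an algebraically closed field $\Omega$ with a real valuation $v$ and a map $S\to\Omega$ which induces $\tilde\nu$. The image of $S$ lies in the valuation ring $V$. Put $E_q=\Omega\otimes_SS^{1/q}$. The ring $S_c$ is an $F$-finite Noetherian domain, so the usual bound for Hilbert--Kunz functions and Kunz's formula for the rank of $S_c^{1/q}$ \cite{Kun76} give a constant $C_\nu$ with
\begin{equation}\label{eq:HK}
\dim_\Omega E_q\leq C_\nu q^n\quad\text{for all }q.
\end{equation}
For a subset $N\subseteq S^{1/q}$ we write $VN$ for the $V$-span of its image in $E_q$.

The following lemma converts a containment which holds in large degrees into one which holds in all degrees, at the cost of multiplying by $T$.

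\begin{lemma}\label{lem:determinant}
Let $y\in R^{1/Q}$, and let $\fb\subseteq S^{1/Q}$ be an ideal generated by finitely many homogeneous elements. Suppose that $yx\in\fb S_\perf$ for all homogeneous $x\in S_\perf$ of sufficiently large degree. Then for every $\lambda\in V$ with $v(\lambda)>0$ we have, in $E_Q$,
\[
\lambda y\cdot VT^{1/Q}\subseteq\fb\cdot VT_+^{1/Q}.
\]
\end{lemma}

\begin{proof}
Choose $M>0$ larger than the degrees of the generators of $\fb$, and so large that the hypothesis holds in degrees at least $M$. Let $q\geq Q$. Since the inclusions $S^{1/q}\subseteq S^{1/qq'}$ split, we have
\begin{equation}\label{eq:highdegree}
yx\in\fb\,S_+^{1/q}\quad\text{for all homogeneous }x\in S^{1/q}\text{ with }\deg(x)\geq M.
\end{equation}

Put $N=E_Q/(\fb\cdot VT_+^{1/Q})$, and suppose that the lemma fails. Then the class of $\lambda y\tau^{1/Q}$ in $N$ is nonzero for one of the generators $\tau$ of Lemma~\ref{lem:T}. The ideals of $V$ are totally ordered, so the annihilator of the class of $y\tau^{1/Q}$ is contained in $\lambda V$.

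Let $\epsilon>0$. Choose $m\geq1$ and $s\in S_m$ with $\tilde\nu(s)\leq\epsilon m$. Choose $q\geq\max\{m,Qq'\}$, where $q'$ belongs to $\tau$, and put $x=s^{\lceil Mq/m\rceil/q}$. Then $x\in S^{1/q}$ has degree at least $M$, and $\tilde\nu(x)\leq\epsilon(M+1)$.

Put $a=(q/Qq')^n$. Taking $Q$th roots in Lemma~\ref{lem:T} gives $r_1,\dots,r_a\in S^{1/q}$ and $S^{1/Q}$-linear maps $\varphi_i:S^{1/q}\to T^{1/Q}$ such that $\varphi_i(r_j)=\delta_{ij}\tau^{1/Q}$ and $\varphi_i(S_+^{1/q})\subseteq T_+^{1/Q}$. Extend the $\varphi_i$ to $\Omega$-linear maps $E_q\to E_Q$.

Let $\Lambda\subseteq E_q$ be the $V$-algebra generated by $x,r_1,\dots,r_a$. The $q$th powers of these elements lie in $V$. So $\Lambda$ is a finite free $V$-module, of rank at most $C_\nu q^n$ by \eqref{eq:HK}. Since $x^q$ acts as a scalar,
\[
v(\det(x\mid\Lambda))=\operatorname{rank}(\Lambda)\,\tilde\nu(x)\leq C_\nu q^n\epsilon(M+1).
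\]

The $V$-linear map $(y\varphi_i)_i:\Lambda\to N^a$ kills $x\Lambda$ by \eqref{eq:highdegree}. It sends $r_j$ to the class of $y\tau^{1/Q}$ in the $j$th coordinate. Hence the free module $\Lambda'=x\Lambda+\sum_jVr_j$ has a surjection onto $(V/\lambda V)^a$ which kills $x\Lambda$. This lifts to a split surjection $\Lambda'\to V^a$. In suitable bases, $a$ rows of the matrix of the inclusion $x\Lambda\subseteq\Lambda'$ are therefore divisible by $\lambda$. As $x\Lambda\subseteq\Lambda'\subseteq\Lambda$, we see that $\lambda^a$ divides $\det(x\mid\Lambda)$. Thus
\[
v(\lambda)\leq(Qq')^nC_\nu(M+1)\,\epsilon.
\]
This is false for small $\epsilon$.
\end{proof}

\begin{proposition}\label{prop:induction}
In Setting~\ref{setting}, if $w$ is continuous on $\cX$, then $S$ is Noetherian.
\end{proposition}

\begin{proof}
Let $\fq$ be a homogeneous compatible prime of $S$. Either $(S/\fq)_+=0$, or $S/\fq$ inherits the data of Setting~\ref{setting}. In the second case its space $\cX$ is $\{\nu\in\cX\mid\nu(\fq)=\infty\}$, and its function $w$ is the restriction of $w$. These primes do not contain $c$, so they satisfy the ascending chain condition. By Noetherian induction we may assume that $S/\fq$ is Noetherian for every nonzero homogeneous compatible prime $\fq$.

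Call $\nu\in\cX$ \emph{good} if $\tilde\nu(S_+)=0$. For homogeneous $s$, the function $\nu\mapsto\tilde\nu(s)$ is continuous because $w$ is. This gives the following.
\begin{itemize}
\item[$(**)$] Given a compact set of good points and $\theta>0$, there is a finite set $\Sigma\subseteq S_+$ of homogeneous elements, containing the $b_i$, such that $\tilde\nu(\Sigma)<\theta$ on an open neighborhood of that set.
\end{itemize}

We claim that every point of $\cX$ is good. Choose homogeneous $\tau_1,\dots,\tau_r\in T$ which generate $T_c$, and let
\[
\cZ=\{\nu\in\cX\mid\nu(\tau_j)=\infty\text{ for all }j\}.
\]
This set is compact. The minimal primes of the radical ideal $T_c$ are nonzero, homogeneous, and compatible. So each $\nu\in\cZ$ factors through one of the Noetherian rings $S/\fq$. The infimum defining $w(\nu)$ is then attained on one of finitely many algebra generators. Hence the points of $\cZ$ are good.

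Choose $0<\theta\in\Z[1/p]$ with $(r+1)\ell\theta\leq1/q_0$, and put $y=c^{\ell\theta}$. Apply $(**)$ to $\cZ$ to get $\Sigma$ and an open set $W\supseteq\cZ$. The function $\min_j\tilde\nu(\tau_j)$ is finite and continuous on the compact set $\cX\setminus W$, so it is bounded there. For large $Q$ we therefore have $y\in R^{1/Q}$ and
\[
\tilde\nu\big(\Sigma\cup\{\tau_1^{1/Q},\dots,\tau_r^{1/Q}\}\big)<\theta\quad\text{for all }\nu\in\cX.
\]
By Lemma~\ref{lem:division}, the element $y$ and the ideal $\fb=(\Sigma,\tau_1^{1/Q},\dots,\tau_r^{1/Q})S^{1/Q}$ satisfy the hypothesis of Lemma~\ref{lem:determinant}.

Suppose that $\nu\in\cX\setminus\cZ$ is not good, and use the notation $V,v,E_Q$ for this point. Choose $\varpi\in V$ with $0<v(\varpi)\leq\tilde\nu(S_+)$. Choose $\lambda\in V$ with $0<(r+1)v(\lambda)<v(\varpi)$, and put $z=\lambda y$. The modules $\cT=VT^{1/Q}$ and $\cT_+=VT_+^{1/Q}$ are ideals of the ring $VS^{1/Q}$. The elements of $\Sigma$ act on them as scalars in $\varpi V$. So Lemma~\ref{lem:determinant} gives
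\[
z\cT\subseteq\varpi\cT+\sum_{j=1}^r\tau_j^{1/Q}\cT_+.
\]
Let $N_0$ be the $VS^{1/Q}$-submodule of $\cT/\varpi\cT$ generated by the $\tau_j^{1/Q}$. Then $z$ maps $\cT/\varpi\cT$ into $\cT_+N_0$. By the Cayley--Hamilton theorem, some element of $z^r+\cT_+$ kills $N_0$. Multiplying once more by $z$, we find $f\in\cT_+$ with
\begin{equation}\label{eq:CH}
(z^{r+1}+f)\cT\subseteq\varpi\cT.
\end{equation}

By \eqref{eq:margin} there is a map $\varphi=\Phi_Q(c^a\,\cdot\,)$ with $\varphi(y^{r+1})=1$. Its extension $E_Q\to\Omega$ satisfies $\varphi(\cT)\subseteq VT$ and $\varphi(\cT_+)\subseteq VS_+\subseteq\varpi V$. An element $\tau\in T$ belongs to $\cT$ and acts on $E_Q$ as a scalar. Applying $\varphi$ to \eqref{eq:CH} thus gives $(\lambda^{r+1}+\varphi(f))\tau\in\varpi VT$. Since $\varphi(f)\in\varpi V$, we get $\lambda^{r+1}\tau\in\varpi VT$ for all $\tau\in T$. Hence
\[
(r+1)v(\lambda)+\tilde\nu(T)\geq v(\varpi)+\tilde\nu(T).
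\]
The number $\tilde\nu(T)$ is finite because $\nu\notin\cZ$. This contradicts the choice of $\lambda$ and proves the claim.

Finally, apply $(**)$ to all of $\cX$, with the same $\theta$, to get a finite set $\Sigma'\subseteq S_+$. By Lemma~\ref{lem:division} there is an $M$ such that every $s\in S_m$ with $m\geq M$ satisfies $c^{\ell\theta}s\in\Sigma'S^{1/q}$ for $q\gg0$. By \eqref{eq:margin} we conclude that $s\in\Sigma'S$. Therefore the ideal $S_+$ is generated by $\Sigma'$ and the finitely generated $R$-modules $S_m$ with $0<m<M$. So $S$ is Noetherian.
\end{proof}

\begin{theorem}\label{thm:main}
Let $S=\bigoplus_{m\geq0}S_m$ be a graded Krull domain such that $R=S_0$ is essentially of finite type over $k$. Assume that $S$ is a graded subring of a Noetherian $\mathbb N$-graded domain $S'$ with $S'_0=R$. Let $c\in R$. If $S_c$ is Noetherian and some $S$-linear map $\Phi:S^{1/q_0}\to S$ with $q_0>1$ sends $c^{1/q_0}$ to $1$, then $S$ is Noetherian.
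\end{theorem}

\begin{proof}
We may assume that $S_+\neq0$ and that $c$ is not a unit. After replacing $\Phi$ by its homogeneous component of degree zero, we may assume that it preserves degrees.

Choose finitely many homogeneous elements of $S$ which generate $S_c$ over $R_c$. Let $B$ be the normalization of the $R$-algebra that they generate. Then $B\subseteq S$ is a finitely generated graded $R$-algebra and $B_c=S_c$. Only finitely many height one primes of $B$ contain $c$. The valuation $\nu$ of such a prime, normalized by $\nu(c)=1$, extends to a real valuation of $\Frac(S')$. Since $S'$ is finitely generated over $R$, there is an integer $C\geq1$ with $\nu(S'_m)\geq-Cm$ for all $m$ and all these $\nu$. As $B$ is normal, $c^{Cm}S_m\subseteq B$. We are thus in Setting~\ref{setting}, and by Proposition~\ref{prop:induction} it remains to show that $w$ is continuous.

The function $w$ is an infimum of continuous functions, so it is upper semicontinuous. Let $\Gamma$ be the set of normalized valuations of the height one primes of $S$ which contain $c$. Since $S$ is Krull, $\Gamma$ is finite and $S=\{x\in B_c\mid\gamma(x)\geq0\text{ for all }\gamma\in\Gamma\}$. Localizing $\Phi$ and using Lemma~\ref{lem:DVR}, we see that the corresponding valuation rings are $F$-finite. So Theorem~\ref{thm:continuity} applies.

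Let $\nu\in\cX$ and $\eta>0$, and let $U$ be the open set given by that theorem. Then $\tilde\nu\in\cK\subseteq U$. For all $\nu'\in\cX$ near $\nu$ we have $(\nu')^{-w(\nu)}\in U$. This gives $\nu'(S_m)-mw(\nu)\geq-\eta Cm$ for all $m$, that is, $w(\nu')\geq w(\nu)-\eta C$. Hence $w$ is also lower semicontinuous.
\end{proof}

\subsection{Canonical algebras of \texorpdfstring{$F$}{F}-pure rings are Noetherian}

To apply Theorem~\ref{thm:main} to a single ring we need a parameter $c$ along which to split. We obtain one from the deformation to the normal cone.

\begin{proposition}\label{prop:filtration}
Let $A=\bigoplus_{m\geq0}A_m$ be a Noetherian normal graded domain with $A_0$ essentially of finite type over $k$. Let $v_1,\dots,v_r$ be graded discrete $\Q$-valued valuations which are nonnegative on $A$. For $j\in\Z$ put $\fa_j=\{a\in A\mid v_i(a)\geq j\text{ for all }i\}$. Suppose that, for some $q>1$, there is a degree preserving $A$-linear map $\varphi:A^{1/q}\to A$ such that
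\[
\varphi(1)=1,\qquad\varphi(\fa_{qj-1}^{1/q})\subseteq\fa_j\quad\text{for all }j\geq1.
\]
Then $\bigoplus_{m\geq0}(A_m\cap\fa_m)$ is Noetherian.
\end{proposition}

\begin{proof}
Let $c$ be a variable of degree zero, and put
\[
S=\bigoplus_{m,h\geq0}(A_m\cap\fa_{m-h})\,c^h\subseteq A[c].
\]
This ring is cut out of $A[c]$ by the $r$ discrete valuations which send $\sum a_{m,h}c^h$ to $\min\{v_i(a_{m,h})-m+h\}$. So it is a Krull domain. Moreover $S_0=A_0[c]$, and $S_c=A[c^{\pm1}]$ is Noetherian.

Define an $A[c]$-linear map $\Phi:A[c]^{1/q}\to A[c]$ by sending $a^{1/q}c^{h/q}$ to $\varphi(a^{1/q})c^{(h-1)/q}$ if $q\mid h-1$, and to $0$ otherwise. Then $\Phi(c^{1/q})=1$. Let $a\in A_m\cap\fa_{m-h}$. The image of $a^{1/q}c^{h/q}$ is zero unless $m=qm'$ and $h=qh'+1$. In that case $a\in\fa_{q(m'-h')-1}$, so $\varphi(a^{1/q})\in A_{m'}\cap\fa_{m'-h'}$. Hence $\Phi(S^{1/q})\subseteq S$.

By Theorem~\ref{thm:main} the ring $S$ is Noetherian. The ring in the statement is the quotient of $S$ by the sum of the terms with $h>0$.
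\end{proof}

\begin{theorem}\label{thm:adjoint}
Let $X$ be as in Subsection~\ref{subsec:sections}, and let $D$ be a $\Q$-divisor such that $\cR(X,D)$ is Noetherian, for example a semiample divisor.
\begin{enumerate}
\item Let $E$ be an effective $\Q$-divisor. If $X$ has a splitting along the support of $E$, then $\cR(X,D-E)$ is Noetherian.
\item If $(X,\Delta)$ is globally sharply $F$-split, then $\cR(X,K_X+\Delta+D)$ is Noetherian.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) After multiplying both divisors by a positive integer, we may assume that $D$ and $E=\sum e_PP$ are integral. By Lemma~\ref{lem:splittings}(2) there is a splitting $\varphi$ along $E$. Put $A=\cR(X,D)$. For each component $P$ of $E$ consider the valuation $\ord_{P,D}/e_P$ from \eqref{eq:gauss}. In the notation of Proposition~\ref{prop:filtration}, we have $A_m\cap\fa_j=H^0(X,mD-jE)t^m$ for $j\geq0$. Lemma~\ref{lem:splittings}(1), with $N=mD-jE$, shows that $\varphi(\fa_{qj-1}^{1/q})\subseteq\fa_j$. The proposition now gives the result.

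(2) By Lemma~\ref{lem:splittings}(3) there is a splitting along a divisor $G\geq(q-1)\Delta$ with $G\sim(1-q)K_X$. The $\Q$-divisor $E=\frac1{q-1}G-\Delta$ is effective, is supported on $G$, and satisfies $-E\sim_\Q K_X+\Delta$. Apply (1).
\end{proof}

\begin{corollary}\label{cor:canonical}
Let $R$ be a normal domain essentially of finite type over $k$, and let $(R,\Delta)$ be a sharply $F$-pure pair. Then $\cR(K_R+\Delta)$ is Noetherian. The morphism $Y=\Proj\cR(K_R+\Delta)\to\Spec(R)$ is small. If $\Delta_Y$ is the strict transform of $\Delta$, then $K_Y+\Delta_Y$ is $\Q$-Cartier and relatively ample, and $(Y,\Delta_Y)$ is globally sharply $F$-split. In particular, every flipping contraction with base $(\Spec(R),\Delta)$ has a flip.
\end{corollary}

\begin{proof}
Take $X=\Spec(R)$ and $D=0$ in Theorem~\ref{thm:adjoint}(2). By \cite[Lemma~6.2]{KM98}, $Y$ is normal, the morphism is small, and $K_Y+\Delta_Y$ is $\Q$-Cartier and relatively ample. This is the definition of the flip. The condition for $\varphi:K^{1/q}\to K$ to be a splitting along a divisor can be checked in codimension one, so it passes from $\Spec(R)$ to $Y$.
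\end{proof}

Proposition~\ref{prop:filtration} also applies to ideals of larger height. Following De Stefani, Monta\~no, and N\'u\~nez-Betancourt \cite{DMN24}, an ideal $I$ is \emph{symbolic $F$-split} if some splitting $\varphi:R^{1/p}\to R$ satisfies $\varphi((I^{(np+1)})^{1/p})\subseteq I^{(n+1)}$ for all $n\geq0$.

\begin{corollary}
Let $R$ be a regular domain essentially of finite type over $k$. The symbolic Rees algebra of a symbolic $F$-split radical ideal $I\neq0$ is Noetherian.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:filtration} to $A=R[t]$ and the order valuations of the minimal primes of $I$, extended by giving $t$ the value $0$. Then $\fa_j=I^{(j)}[t]$. The hypothesis holds with $q=p$ because $pj-1\geq(j-1)p+1$.
\end{proof}

The sign of the canonical divisor in Theorem~\ref{thmA} cannot be reversed.

\begin{example}
Let $X$ be the blowup of $\mathbb P^2$ at twelve points of an ordinary smooth cubic. Let $Z\sim-K_X$ be the strict transform of the cubic and $H$ the pullback of a line. Choose the points so that $(H+Z)|_Z$ is not torsion. Then $X$ is Frobenius split, and $\cR(X,H+Z)$ is not Noetherian by Zariski's example \cite{Zar62}. For $n\gg0$ the divisor $L=nH+Z$ is ample, and $R=\cR(X,L)$ is a normal $F$-pure domain. The algebra $\cR(-K_R)=\bigoplus_{m\geq0,\,j\in\Z}H^0(X,mZ+jL)$ is not Noetherian, because its terms with $m=(n-1)j$ form the direct summand $\cR(X,n(H+Z))$.
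\end{example}

\subsection{Splitting primes and deformation of \texorpdfstring{$F$}{F}-purity}

We first record Theorem~\ref{thm:main} for families of varieties.

\begin{proposition}\label{prop:closure}
Let $X$ be as in Subsection~\ref{subsec:sections} and let $0\neq c\in R$. Suppose that $X$ has a splitting along $\Div(c)$. If $D$ is a $\Q$-divisor and $\cR(X,D)_c$ is Noetherian, then $\cR(X,D)$ is Noetherian.
\end{proposition}

\begin{proof}
We may assume that $D$ is integral. If $\varphi:K^{1/q}\to K$ is the splitting, then $\varphi(c^{-1/q}\,\cdot\,)$ maps $\cO_X^{1/q}$ to $\cO_X$ and $c^{1/q}$ to $1$. Extend it to $\cR(X,D)^{1/q}$ and apply Theorem~\ref{thm:main}.
\end{proof}

\begin{theorem}\label{thm:splittingprime}
Let $(R,\fm)$ be a normal $F$-pure local domain, essentially of finite type over $k$, with splitting prime $\cP$. For a $\Q$-divisor $D$, the algebra $\cR(D)$ is Noetherian if and only if $\cR(D)\otimes_RR_\cP$ is Noetherian.
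\end{theorem}

\begin{proof}
We may assume that $D$ is integral. Put $S=\cR(D)$ and suppose that $S\otimes_RR_\cP$ is Noetherian. Choose $0\neq a\in R$ with $S_a=R_a[t]$. There is a normal finitely generated $R$-algebra $B\subseteq S$ with $B_a=S_a$ and $B\otimes_RR_\cP=S\otimes_RR_\cP$.

Finitely many height one primes of $B$ contain $a$. Choose $c\in R\setminus\cP$ lying in each of those which meet $R\setminus\cP$. A height one prime $\fp$ of $B$ with $c\notin\fp$ either avoids $a$ or avoids $R\setminus\cP$. In both cases $S\subseteq B_\fp$. Hence $S_c=B_c$ is Noetherian. Since $c\notin\cP$, there is a splitting along $\Div(c)$, and Proposition~\ref{prop:closure} shows that $S$ is Noetherian. The converse is clear.
\end{proof}

Recall that $(R,\Div(f))$ is \emph{$F$-pure} if some $R$-linear map $R^{1/p}\to R$ sends $f^{(p-1)/p}$ to $1$. We use two known facts about an $F$-finite Noetherian local ring $(A,\fn)$ and a non-zero-divisor $f\in\fn$ with $A/(f)$ $F$-pure.
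\begin{enumerate}
\item[(i)] If $A$ is $\Q$-Gorenstein and $A/(f)$ is $(G_1)$ and $(S_2)$, then $(A,\Div(f))$ is $F$-pure \cite[Theorem~A]{PST}.
\item[(ii)] The map $f^{p-1}F$ is injective on $H^i_\fn(A)$ for every $i$; see \cite{HMS14} and \cite[Section~3]{MQ18}.
\end{enumerate}

\begin{theorem}\label{thm:deformation}
Let $(R,\fm)$ be a normal local domain, essentially of finite type over $k$, and let $0\neq f\in\fm$.
\begin{enumerate}
\item Suppose that $(R,\Div(f))$ is $F$-pure. This holds if $R$ is $\Q$-Gorenstein and $R/(f)$ is $(G_1)$, $(S_2)$, and $F$-pure. If $D$ is a Weil divisor such that $\cR(D)_f$ is Noetherian, then $\cR(D)$ is Noetherian and $\cR(D)/(f)$ is $F$-pure.
\item Suppose that $R_f$ is $\Q$-Gorenstein. Then $(R,\Div(f))$ is $F$-pure if and only if $\cR(-K_R)$ is Noetherian and $\cR(-K_R)/(f)$ is $F$-pure.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The second sentence is (i). Let $\varphi:R^{1/p}\to R$ send $f^{(p-1)/p}$ to $1$. Then $\varphi'=\varphi(f^{(p-1)/p}\,\cdot\,)$ is a splitting along $\Div(f)$. So $S=\cR(D)$ is Noetherian by Proposition~\ref{prop:closure}. The extension of $\varphi'$ to $S^{1/p}$ maps $(fS)^{1/p}$ into $f\varphi(S^{1/p})\subseteq fS$. It therefore induces a splitting of $S/fS$.

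(2) Put $S=\cR(-K_R)$. The ring $S_f$ is Noetherian, so the forward direction follows from (1). Conversely, suppose that $S$ is Noetherian and $S/fS$ is $F$-pure. Let $(A,\fn)$ be the localization of $S$ at $\fm+S_+$, and let $d=\dim(A)$. A Noetherian anticanonical algebra is quasi-Gorenstein; see \cite[Theorem~4.5]{GHNV90} and \cite[Section~2]{CEMS18}. So $H^d_\fn(A)$ is the injective hull of the residue field. By (ii), the map $A\to A^{1/p}$ which sends $1$ to $f^{(p-1)/p}$ stays injective after tensoring with this module. It therefore splits. Restrict a splitting to $R^{1/p}$ and compose it with the retraction $A\to A/S_+A=R$. This shows that $(R,\Div(f))$ is $F$-pure.
\end{proof}

\end{document}
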